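\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title[Complete Embedded Minimal Surfaces]{Complete embedded minimal surfaces in arbitrary three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complete Riemannian 3-manifold contains a complete embedded minimal surface. Nothing is assumed about the curvature, the volume, the topology or the ends. More precisely, there is a complete embedded minimal surface with stable two-sided cover, or a properly embedded one of index at most one, or else a properly embedded one of genus zero through every point. We fill a large compact domain to a closed manifold, as M. Li did for the free boundary problem, and simplify the filling until it is a mean convex ball.
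\end{abstract}

\maketitle

\tableofcontents

\section{Background and motivation}

This paper concerns the following existence problem. All manifolds and metrics are smooth.

\begin{question}
Does every complete Riemannian three-manifold $(M^3,g)$ contain a complete embedded minimal surface?
\end{question}

Here $M$ is connected and has no boundary. As is customary, a \emph{complete embedded} surface is a non-empty connected surface without boundary which is injectively immersed and whose induced metric is complete. It is \emph{properly embedded} if the inclusion is a proper map.

For closed $M$ the answer is yes, by the min-max theory of F. Almgren and J. Pitts \cite{Pitts}. For compact manifolds with boundary, M. Li \cite{Li} introduced a min-max construction of free boundary minimal surfaces which needs no convexity of the boundary. See \cite{LiZhou}, \cite{BLPS} and \cite{SSWZ} for later developments.

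For non-compact $M$, the known results restrict the geometry. R. Montezuma \cite{Montezuma} treated manifolds which contain a bounded mean concave domain and are controlled at infinity. P. Collin, L. Hauswirth, L. Mazet and H. Rosenberg \cite{CHMR} treated hyperbolic manifolds of finite volume, and G. Chambers and Y. Liokumovich \cite{CL} treated all manifolds of finite volume. M. Gromov \cite{Gromov} and A. Song \cite{Song2} showed that either there is a complete minimal surface of finite area, or every compact domain has a possibly singular mean convex foliation. The second alternative yields no minimal surface. O. Chodosh and D. Ketover \cite{CK} found minimal planes in asymptotically flat manifolds without closed minimal surfaces, and L. Mazet and H. Rosenberg \cite{MazetRosenberg} extended their theorem. It is pointed out in \cite{CK} that no such result is known for a general complete metric on $\R^3$. To our knowledge, \textbf{Question 1} has been open even in that case.

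One would like to find minimal surfaces in larger and larger compact domains and pass to a limit. However, the domains cannot always be chosen mean convex, the surfaces may drift to infinity, and those which do not drift come with no bound on area or index. We overcome these difficulties and answer \textbf{Question 1} affirmatively.

\begin{theorem}\label{main}
Every complete Riemannian three-manifold $(M^3,g)$ contains a complete embedded minimal surface. In fact, one or more of the following statements is true:
\begin{itemize}
\item[(i)] $M$ contains a complete embedded minimal surface whose two-sided cover is stable;
\item[(ii)] $M$ contains a properly embedded minimal surface of index at most one;
\item[(iii)] every point of $M$ lies on a properly embedded minimal surface of genus zero.
\end{itemize}
\end{theorem}

We do not claim that the surface in (i) is proper. The third alternative is needed only when the topology of $M$ is simple. In the language of \cite{Li}, all compact domains must then have filling genus zero.

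\begin{theorem}\label{topology}
Suppose that $H_1(M;\Z_2)\neq0$, or that some compact domain of $M$ does not embed in $S^3$. Then (i) or (ii) holds in Theorem \ref{main}.
\end{theorem}

Curvature conditions which restrict stable surfaces give properness.

\begin{corollary}\label{curvature}
A complete three-manifold with positive Ricci curvature, or with scalar curvature bounded below by a positive constant, contains a properly embedded minimal surface.
\end{corollary}

We place a compact domain inside a closed manifold, as is also done in \cite{Li}, and run the closed theory there. As in the genus bound of \cite{Li}, the topology of the surface is then governed by that of the filling. We use fillings repeatedly, although we do not use the theorems of \cite{Li}. If (i) and (ii) fail, minimal surfaces of low index in a filling stay away from any given compact part of $M$. We may therefore cut along them and fill again, and that part of $M$ is not disturbed. In this way the filling is reduced to a mean convex ball.

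Several other ideas are borrowed. Cutting along stable surfaces and then flowing by mean curvature follows Gromov \cite{Gromov} and Song \cite{Song1} \cite{Song2}. The disk through a given point comes from the degree theory of F. Tomi and A. Tromba \cite{TT} and B. White \cite{White89}, by the flipping argument of \cite{CK}. The passage to the limit rests on the theory of T. Colding and W. Minicozzi \cite{CM}.

In section 2 we give two examples which explain the form of Theorem \ref{main}. Section 3 contains definitions and the results we quote. In section 4 we describe the construction and reduce Theorem \ref{main} to four propositions. These are proved in sections 5 to 8, except for a genus bound, which is proved in section 9 together with Theorem \ref{topology} and Corollary \ref{curvature}. Two elementary lemmas are left to the appendices.

\section{Two examples}

The examples in this section are not used in the proofs. Recall that if the scalar curvature is bounded below by a positive constant, then a two-sided stable minimal surface has bounded intrinsic inradius \cite{GL}. A complete two-sided minimal surface of finite index is stable outside a compact set, so in such a manifold it is compact.

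First, let $M=\R^3$ with the metric $dr^2+\tanh^2(r)\,g_{S^2}$. The scalar curvature is at least $2$. The spheres about the origin are strictly convex, so there is no closed minimal surface. Hence (i) and (ii) both fail. The planes through the origin are minimal, and they have infinite index. Thus Question 1 cannot be answered by a construction which keeps the index bounded.

Second, let $M=S^2\times\R$ with the metric $dt^2+(1+\epsilon\tanh t)^2g_{S^2}$, where $\epsilon>0$ is small. Again (i) and (ii) fail, and great circles times $\R$ are minimal annuli. In this manifold no compact mean convex domain contains a slice $S^2\times\{t\}$ in its interior. Indeed, one of its boundary components would separate the slice from the lower end, and the maximum principle would be violated at the highest point of that component. To solve a Plateau problem, we must first close up the lower end artificially.

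\section{Definitions and preliminaries}

From now on $(M^3,g)$ is complete, and $B_r(x)$ is an open geodesic ball for $g$.

\subsection{Minimal surfaces}

The index of a minimal surface is computed on normal vector fields with compact support in its interior. By logarithmic cutoff, it does not change if a discrete set is removed. The \emph{two-sided cover} of a surface is the surface itself if it has a unit normal $\nu$, and the double cover on which $\nu$ is defined otherwise. The Jacobi operator is $J=\Delta+|A|^2+\operatorname{Ric}(\nu,\nu)$. The normal graph of $\epsilon u$ has mean curvature vector $\epsilon(Ju)\nu+O(\epsilon^2)$. A domain is \emph{strictly mean convex} if the mean curvature vector of its boundary is nowhere zero and points inward.

\subsection{Laminations}

A \emph{minimal lamination} of an open set is a relatively closed subset which in local charts is a product of a disk with a closed subset of an interval, the disks (\emph{plaques}) being minimal. A \emph{limit leaf} is a leaf on which other plaques accumulate. The leaves of a minimal lamination of $M$ are complete and embedded. If there are no limit leaves, then all leaves are properly embedded.

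\begin{theorem}\label{lam}
The following hold in any Riemannian three-manifold.
\begin{itemize}
\item[(a)] \cite{Schoen} Let $\Sigma$ be a two-sided stable minimal surface, and suppose the intrinsic ball of radius $r\le1$ about $y\in\Sigma$ has compact closure in the interior of $\Sigma$. Then $|A|(y)\le C/r$, where $C$ depends only on local bounds for the ambient metric.
\item[(b)] \cite[Part IV, Appendix B]{CM} Embedded minimal surfaces without boundary in an open set, properly contained in it and with locally uniformly bounded curvature, subconverge to a minimal lamination. The convergence holds as sets, and smoothly on each local sheet.
\item[(c)] \cite{MPR2} A minimal lamination of a punctured ball $B_r(z)\setminus\{z\}$ with $|A|\le C/d(\cdot,z)$ extends to a minimal lamination of $B_r(z)$.
\item[(d)] \cite{MPR1} The two-sided cover of a limit leaf is stable.
\end{itemize}
\end{theorem}

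We will use the following consequence of (b).
\begin{itemize}
\item[($*$)] Suppose compact surfaces $\Sigma_j$ converge as in (b) to a lamination without limit leaves, and $\Sigma'$ is a compact connected domain in a leaf. If $T$ is a thin tubular neighborhood of $\Sigma'$, then for large $j$ the projection $\Sigma_j\cap T\to\Sigma'$ is a non-empty finite covering, and its sheets converge smoothly to $\Sigma'$.
\end{itemize}

The next theorem is the local structure theorem of Colding and Minicozzi \cite{CM}, \cite{CM5}. For its use in Riemannian three-manifolds, see \cite{MR} and \cite{BT}. Like (a) and (b), it depends only on local bounds for the metric, and we apply all three to metrics converging smoothly to $g$ on compact sets.

\begin{theorem}\label{CM}
Let $\Sigma_j$ be compact embedded minimal surfaces whose boundaries leave every compact subset of $M$. Suppose that for each compact $K\subset M$ there is $r>0$ such that all components of $\Sigma_j\cap B_r(x)$ are disks, for $x\in K$ and $j$ large. Then there are a closed set $\cS\subset M$ and a minimal lamination $\cL$ of $M\setminus\cS$ such that a subsequence converges to $\cL$ on $M\setminus\cS$ with locally bounded curvature.

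Moreover, for each compact $K$ and all sufficiently small $\delta>0$, every $q\in\cS\cap K$ lies on a smooth minimal disk $\Delta_q$ such that
\begin{itemize}
\item[(1)] $\Delta_q\subset\overline{B_\delta(q)}$, $\partial\Delta_q\subset\partial B_\delta(q)$, and in normal coordinates at $q$ the disk is a graph with gradient at most $1/100$;
\item[(2)] $\Delta_q\cap\cS=\{q\}$, and $\Delta_q\setminus\{q\}$ is contained in a limit leaf of $\cL$.
\end{itemize}
\end{theorem}

\subsection{Fillings}

When $M$ is non-compact, we fix an exhaustion by compact connected smooth domains with $M_j\subset\Int M_{j+1}$.

\begin{definition}
A \emph{$j$-filling} is a compact connected Riemannian three-manifold $(N,h)$, possibly with boundary, together with an embedding $M_j\subset\Int N$ such that $\|h-g\|_{C^j(M_j)}\le1/j$. A filling is \emph{clean} if it is orientable, its boundary is non-empty and strictly mean convex, and it contains no closed embedded minimal surface.
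\end{definition}

A $j$-filling is also an $i$-filling for $i\le j$. Outside $M_j$, neither its topology nor its metric need be related to $M$. Given subsets $X_j$ of $j$-fillings, we say that $X_j$ \emph{leaves} a compact set $K\subset M$ if $X_j\cap K=\emptyset$ for all large $j$.

\subsection{Minimal surfaces in compact manifolds}

A metric on a closed manifold is \emph{bumpy} if no closed immersed minimal surface has a non-trivial Jacobi field. Bumpy metrics are $C^\infty$-dense \cite{White17}. For such a metric, a two-sided closed stable minimal surface is strictly stable. By Theorem \ref{lam}(a), only finitely many embedded ones have area below a given bound.

We need min-max theory with the index bound of \cite{MN}. For the case with boundary, see also \cite{Song1} and \cite{SZ}.

\begin{theorem}\label{minmax}
Every closed Riemannian three-manifold contains a closed embedded minimal surface of index at most one. If the metric is bumpy, such a surface can be found in the interior of any compact domain whose boundary is a strictly stable minimal surface.
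\end{theorem}

The next statement is from \cite[\S\S3, 11]{White00}. Part (b) is the avoidance principle (see \cite{HeW}).

\begin{theorem}\label{flow}
Let $Q$ be a smooth strictly mean convex domain in a closed Riemannian three-manifold. Let $\{Q_t\}_{t\ge0}$ be its level set flow, which is a decreasing family of compact sets with $Q_t\subset\Int Q$ for $t>0$. Put $Q_\infty=\bigcap_tQ_t$.
\begin{itemize}
\item[(a)] The boundary of $Q_\infty$ is a finite, possibly empty, union of closed embedded minimal surfaces with stable two-sided covers. For large $t$, $\partial Q_t$ is smooth and strictly mean convex, and it converges smoothly to $\partial Q_\infty$. The convergence is one-sheeted along components of $Q_\infty$ with non-empty interior.
\item[(b)] If $\Sigma\subset\Int Q$ is a compact minimal surface with $\partial\Sigma\subset Q_t$, then $\Sigma\subset Q_t$.
\end{itemize}
\end{theorem}

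\begin{theorem}\label{MY}
\leavevmode
\begin{itemize}
\item[(a)] \cite{MSY} A compact connected orientable three-manifold with non-empty strictly mean convex boundary and no closed embedded minimal surface is a handlebody.
\item[(b)] \cite{MY1}, \cite{MY2} Let $W$ be a compact three-manifold whose boundary consists of faces with non-negative mean curvature, meeting at angles in $(0,\pi)$. A smooth simple closed curve in a face which is null-homotopic in $W$ bounds an embedded least area disk. This disk is stable, and it either lies in $\partial W$ or meets $\partial W$ only along the curve. If $\partial W$ is smooth and strictly mean convex, such disks are transversal to $\partial W$, and disks with disjoint boundaries are disjoint.
\end{itemize}
\end{theorem}

Finally, we quote the degree theory of \cite{White89}, in the Riemannian form given in \cite{HW}. The area bound needed for properness comes from \cite{White09}.

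\begin{theorem}\label{degree}
Let $B$ be a strictly mean convex Riemannian three-ball with no closed embedded minimal surface. Let $\mathcal C$ be the Banach manifold of $C^{4,\alpha}$ embeddings $S^1\to\partial B$. Let $\mathcal D$ be the space of embedded minimal disks in $B$ with a boundary parametrization in $\mathcal C$. Then $\mathcal D$ is a Banach manifold, and the boundary map $\Pi:\mathcal D\to\mathcal C$ is a proper Fredholm map of index zero whose mod $2$ degree is one.
\end{theorem}

\section{The construction}

If $M$ is closed, (ii) holds by Theorem \ref{minmax}. In sections 4 to 8 we therefore make the following assumption.
\begin{itemize}
\item[(H)] $M$ is non-compact, and both (i) and (ii) of Theorem \ref{main} fail.
\end{itemize}
By Theorem \ref{lam}(d), no minimal lamination of $M$ then has a limit leaf.

The construction has four parts. The first says that surfaces of low index are pushed out of $M$. We allow their boundaries to shrink to a point, because this is needed in section 8.

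\begin{proposition}\label{escape}
Let $x\in M$. For infinitely many $j$, let $\Sigma_j$ be a compact embedded minimal surface of index at most one in a $j$-filling. If $\partial\Sigma_j$ leaves every compact subset of $M\setminus\{x\}$, then so does $\Sigma_j$.
\end{proposition}

The second part replaces the mean convex exhaustion which $M$ may lack.

\begin{proposition}\label{clean}
We have $H_1(M;\Z_2)=0$, and for every $i$ there is a clean $i$-filling.
\end{proposition}

The third part produces minimal surfaces which cannot drift away.

\begin{proposition}\label{disks}
For every $j$ there is a clean $j$-filling $N_j$ diffeomorphic to a ball. Each point of $\Int N_j$ lies on an embedded minimal disk $D_j\subset N_j$ with $\partial D_j\subset\partial N_j$.
\end{proposition}

We have no a priori bound for the area or the index of these disks. The fourth part shows that they converge nevertheless.

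\begin{proposition}\label{limit}
If $D_j\subset N_j$ are as in Proposition \ref{disks}, then a subsequence has locally bounded curvature in $M$ and converges to a minimal lamination of $M$.
\end{proposition}

Given $p\in M$, choose the disks $D_j$ through $p$. The limit lamination contains $p$ and has no limit leaves, so its leaf through $p$ is a properly embedded minimal surface. This leaf has genus zero by Lemma \ref{genus}. Hence (H) implies (iii), and Theorem \ref{main} follows.

\section{Surfaces of low index}

The compactness argument in this section is a simple case of the one in \cite{CKM}.

\begin{proof}[Proof of Proposition \ref{escape}]
Suppose not. After passing to a subsequence, all $\Sigma_j$ meet a fixed compact subset of $M\setminus\{x\}$.

Suppose first that there are $y\in M$ and $r_j\to0$ such that, along a further subsequence, $\Sigma_j$ is unstable in $B_{r_j}(y)$. Since the index is at most one, $\Sigma_j$ is then stable outside $\overline{B_{r_j}(y)}$. If there is no such $y$, every point of $M$ has a neighborhood in which $\Sigma_j$ is stable for all large $j$, and we put $y=x$.

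An embedded surface is two-sided in any small ball which misses its boundary. In both cases, Theorem \ref{lam}(a) therefore bounds the curvature of $\Sigma_j$ locally in $M\setminus\{x,y\}$. A subsequence converges there to a minimal lamination, which satisfies $|A|\le C/d(\cdot,\{x,y\})$ near $x$ and $y$.

This lamination is not empty. This is clear unless the points of $\Sigma_j$ in our compact set converge to $y\ne x$. In that case $\Sigma_j$ also meets a fixed small sphere about $y$, because a small ball contains no closed minimal surface.

By Theorem \ref{lam}(c), the lamination extends to $M$. By (H) it has no limit leaves, so any leaf $\Sigma$ is properly embedded. By (H) again, $\Sigma$ has index at least two. So the second variation is negative definite on a two-dimensional space of normal fields supported in a compact connected domain $\Sigma'\subset\Sigma\setminus\{x,y\}$. Lift these fields to the covering of $\Sigma'$ given by $(*)$. Since all sheets converge smoothly, the second variation of $\Sigma_j$ is negative definite on the lifted space for large $j$. This contradicts the index bound.
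\end{proof}

\begin{corollary}\label{miss}
For each compact $K\subset M$ there is $j(K)$ with the following property. If $j\ge j(K)$, and $\Sigma$ is a compact embedded minimal surface of index at most one in a $j$-filling with $\partial\Sigma\cap M_j=\emptyset$, then $\Sigma\cap K=\emptyset$.
\end{corollary}

\begin{proof}
Otherwise a sequence of counterexamples would contradict Proposition \ref{escape}, applied with any $x\notin K$.
\end{proof}

\section{Existence of mean convex fillings}

In this section we prove Proposition \ref{clean}. We begin with the topology.

\begin{lemma}\label{homology}
We have $H_1(M;\Z_2)=0$. For every $j$, the domain $M_j$ embeds in a closed three-manifold $N$ with $H_1(N;\Z_2)=0$.
\end{lemma}

\begin{proof}
Suppose a class $\xi\in H^1(M;\Z_2)$ is non-zero on a loop $\gamma$. Choose $j\ge j(\gamma)$ with $\gamma\subset M_j$. Give the double of $M_{j+1}$ a metric equal to $g$ on $M_j$, and pull $\xi$ back to the double by the folding map. A least area mod $2$ cycle in the Poincar\'e dual class is a smooth closed embedded stable minimal surface, and it meets $\gamma$. This contradicts Corollary \ref{miss}. Hence $H_1(M;\Z_2)=0$, and in particular $M$ is orientable.

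Attach a handlebody to each component of $\partial M_j$ to get a closed manifold $N_0$. Every loop in $N_0$ is homotopic into $M_j$. A mod $2$ cycle in $M_j$ bounds a chain in $M$, so it is homologous in $M_j$ to a cycle in $\partial M_j$. Therefore $H_1(N_0;\Z_2)$ has a basis represented by disjoint knots inside the handlebodies.

By duality, each of these knots has odd intersection with a closed surface which has even intersection with the others. So their meridians are null-homologous mod $2$ in the complement of the link. Integral surgery on the link therefore kills the basis and creates no new classes. The resulting manifold is $N$.
\end{proof}

Fix $i$, put $K=M_i$, and fix $j\ge\max\{i,j(K)\}$. Give the manifold $N$ of Lemma \ref{homology} a bumpy metric which makes it a $j$-filling. Then $N$ is orientable, and every closed connected surface embedded in $N$ is two-sided and separates. By Corollary \ref{miss},
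\begin{equation}\label{avoidK}
\text{closed embedded minimal surfaces of index at most one in $N$ miss $K$.}
\end{equation}

\subsection{Cutting along stable surfaces}

\begin{lemma}\label{core}
There is a compact connected domain $C\subset N$ with $K\subset\Int C$ such that $\partial C$ is empty or consists of stable minimal surfaces, and $\Int C$ contains no closed embedded stable minimal surface.
\end{lemma}

\begin{proof}
Start with $C_0=N$. If $\Int C_l$ contains a closed connected embedded stable minimal surface $\Sigma_l$, cut $C_l$ along it. By \eqref{avoidK}, the connected set $K$ lies in the interior of one of the two pieces. Call that piece $C_{l+1}$.

Suppose the process never stops. Let $\epsilon$ be the constant of Lemma \ref{thin}. The volumes of the $C_l$ decrease, so there is $m$ with $\operatorname{vol}(C_m\setminus C_l)<\epsilon$ for all $l\ge m$. For $l\ge m$, the surface $\Sigma_l$ divides $C_m$ into two domains. The one which does not contain $K$ has volume less than $\epsilon$, and its boundary lies in $\Sigma_l\cup\partial C_m$. By Lemma \ref{thin},
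\[
\operatorname{Area}(\Sigma_l)\le2\operatorname{Area}(\partial C_m).
\]
We obtain infinitely many distinct stable surfaces of bounded area. This is impossible for a bumpy metric.
\end{proof}

\subsection{Cutting along a min-max surface}

By Theorem \ref{minmax}, there is a closed connected embedded minimal surface $\Gamma\subset\Int C$ of index at most one. It is unstable by Lemma \ref{core}, and it misses $K$ by \eqref{avoidK}. Its first eigenfunction $u>0$ satisfies $Ju>0$. Push $\Gamma$ slightly towards $K$ by this function, and call the new surface $\Gamma'$. The side $Q$ of $\Gamma'$ in $N$ which contains $K$ is then strictly mean convex.

Put $P=Q\cap C$ and $S=Q\cap\partial C$, so that $\partial P=\Gamma'\cup S$. Let $E$ be the closure of $Q\setminus C$. It is a domain with boundary $S$, and it may be empty.

Consider the level set flow $Q_t$. By Theorem \ref{flow}(b), $S\subset Q_t$ for all $t$, and hence $E\subset Q_\infty$. A component of $\partial Q_\infty$ is a closed stable minimal surface in $P$. It does not lie in $\Int C$, so by the maximum principle it is a component of $S$. Thus $Q_\infty$ meets the connected set $P\setminus S$ in an open and closed subset. This subset misses $\Gamma'$, so it is empty. We conclude that
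\[
Q_\infty=E.
\]
By Theorem \ref{flow}(a), we can choose $T$ such that $Q_T\cap K=\emptyset$ and, for $t\ge T-1$, the surface $\partial Q_t$ is a strictly mean convex graph over $S$. If $S$ is empty, this means that $Q_t$ is empty.

\subsection{Filling again}

\begin{proof}[Proof of Proposition \ref{clean}]
The first assertion is in Lemma \ref{homology}. For the second, remove $\Int Q_T$ from $Q$. Along each component of $\partial Q_T$, attach the cap given by Lemma \ref{cap}. The result is an orientable $i$-filling $\Omega$ with strictly mean convex boundary $\Gamma'$.

Suppose $\Sigma\subset\Omega$ is a closed connected embedded minimal surface. It does not touch $\Gamma'$. For almost every $t\in(T-1,T)$, the set $\Sigma\cap(Q\setminus\Int Q_t)$ is a compact minimal surface with boundary in $Q_t$. By Theorem \ref{flow}(b), it is contained in $Q_t$. Letting $t\uparrow T$, we find that $\Sigma$ lies in one of the caps. This contradicts Lemma \ref{cap}. Hence $\Omega$ is clean.
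\end{proof}

\section{Existence of minimal disks}

In this section we prove Proposition \ref{disks}. Its two assertions are the two lemmas below.

\begin{lemma}
For every $j$ there is a clean $j$-filling diffeomorphic to a ball.
\end{lemma}

\begin{proof}
Take a clean $i$-filling $\Omega$ with $i\ge\max\{j,j(M_j)\}$. By Theorem \ref{MY}(a), it is a handlebody. By Theorem \ref{MY}(b), a complete system of meridians bounds disjoint stable minimal disks. These disks cut $\Omega$ into a ball, and by Corollary \ref{miss} they miss $M_j$.

It remains to make this ball smooth and strictly mean convex. Let $\Omega'\subset\Int\Omega$ be a parallel domain close to $\Omega$. It is strictly mean convex, it contains $M_j$ in its interior, and its boundary is transversal to the disks. On each disk choose a function $f$ without critical points. For large $\lambda$, the function $u=e^{\lambda f}$ satisfies
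\[
Ju=\bigl(\lambda^2|\nabla f|^2+\lambda\Delta f+|A|^2+\operatorname{Ric}(\nu,\nu)\bigr)u>0.
\]
Hence, for small $\epsilon$, the mean curvature vectors of the graphs of $\pm\epsilon u$ point away from the disk.

Remove from $\Omega'$ the thin region between each such pair of graphs. What remains is a ball whose faces are strictly mean convex and meet at angles less than $\pi$. Rounding the edges in the usual way gives a smooth strictly mean convex ball which contains $M_j$ in its interior. Being a subset of $\Omega$, it contains no closed embedded minimal surface.
\end{proof}

The second lemma is the flipping argument of \cite{CK}.

\begin{lemma}
Let $B$ be as in Theorem \ref{degree}. Then every $p\in\Int B$ lies on a disk in $\mathcal D$.
\end{lemma}

\begin{proof}
Orient $B$. A disk in $\mathcal D$ is oriented by its boundary parametrization, so it divides $B$ into a positive and a negative side. Suppose that no disk contains $p$. Then $\mathcal D$ is the disjoint union of two open and closed sets $\mathcal D_+$ and $\mathcal D_-$, according to the side which contains $p$.

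The space $\mathcal C$ is connected, because an oriented circle in $S^2$ is isotopic to its reverse. So the restrictions of $\Pi$ to $\mathcal D_\pm$ have mod $2$ degrees $d_\pm$, and $d_++d_-=1$. Reversing the parametrization is a diffeomorphism of $\mathcal C$, and it lifts to a diffeomorphism from $\mathcal D_+$ to $\mathcal D_-$. Hence $d_+=d_-$, which is a contradiction.
\end{proof}

\section{Regularity of the limit}

In this section we prove Proposition \ref{limit}. A curve in $D_j$ which lies in a small ball might bound a subdisk which travels far away. We first exclude this by a barrier argument, so that Theorem \ref{CM} applies.

\begin{lemma}\label{ulsc}
For each compact $K\subset M$ there is $r>0$ such that all components of $D_j\cap B_r(x)$ are disks, for $x\in K$ and $j$ large.
\end{lemma}

\begin{proof}
Choose $\rho>0$ such that, for $x\in K$ and $j$ large, the function $d(x,\cdot)^2$ is strictly convex on $B_\rho(x)$ in the metric of $N_j$. Then a compact minimal surface in $B_\rho(x)$ with boundary in $B_r(x)$ is contained in $B_r(x)$.

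Suppose the lemma is false. Along a subsequence, there are $x_j\to x$, $r_j\to0$, and smooth simple closed curves $\gamma_j\subset D_j\cap B_{r_j}(x_j)$ such that the subdisk $E_j\subset D_j$ bounded by $\gamma_j$ is not contained in $B_{r_j}(x_j)$.

The disk $D_j$ divides $N_j$ into two domains $W_j^\pm$, to which Theorem \ref{MY}(b) applies. Let $F_j^\pm\subset W_j^\pm$ be embedded least area disks bounded by $\gamma_j$. They are stable, and their boundaries shrink to $x$. By Proposition \ref{escape}, they miss $\partial B_\rho(x_j)$ for large $j$. Being connected, they lie in $B_\rho(x_j)$, and hence in $B_{r_j}(x_j)$.

In particular, neither of them equals $E_j$. Since $\partial N_j$ is strictly mean convex, it follows that neither lies in $\partial W_j^\pm$. So they meet $D_j$ only along $\gamma_j$, and $F_j^+\cup F_j^-$ is an embedded sphere. This sphere bounds a region $R\subset B_{r_j}(x_j)$.

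The disks $F_j^\pm$ lie on opposite sides of $D_j$. Hence the two components of $D_j\setminus\gamma_j$ lie on opposite sides of the sphere. The component containing $\partial D_j$ is outside $R$. Therefore $E_j\subset R\subset B_{r_j}(x_j)$, which is a contradiction.
\end{proof}

Let $\cS$ and $\cL$ be given by Theorem \ref{CM} for a subsequence of the $D_j$. The next lemma is in the spirit of \cite{CM5} and \cite{BT}. We include a proof, since completeness is the point at issue.

\begin{lemma}\label{complete}
If $\cS\neq\emptyset$, then $M$ contains a complete embedded minimal surface whose two-sided cover is stable.
\end{lemma}

\begin{proof}
Let $L$ be a limit leaf of $\cL$, which exists by Theorem \ref{CM}(2). Put
\[
\Sigma=L\cup\{q\in\cS:\Delta_q\setminus\{q\}\subset L\}.
\]
This is a smooth connected injectively immersed minimal surface, and the added points form a discrete subset of it. By Theorem \ref{lam}(d) and logarithmic cutoff, its two-sided cover is stable.

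Suppose $\Sigma$ is not complete. Then there is a path $\sigma:[0,1)\to\Sigma$ of finite length which has no limit in $\Sigma$. It converges in $M$ to a point $z$. If $z\notin\cS$, the end of $\sigma$ would stay in a single plaque of a chart at $z$, and it would converge in $\Sigma$. So $z\in\cS$.

Fix $\delta$ as in Theorem \ref{CM} for a compact neighborhood of $z$ containing $U=B_{\delta/10}(z)$. After discarding an initial part, we may assume that $\sigma$ has length less than $\delta/100$.

\textit{Claim 1:} The path $\sigma$ is disjoint from $\Delta_q$ for every $q\in\cS\cap U$.

If it met $\Delta_q$, then $\Delta_q$ would be contained in $\Sigma$. The rest of $\sigma$ is too short to reach $\partial\Delta_q$. It would therefore stay in $\Delta_q$ and converge in $\Sigma$. This proves Claim 1.

In particular, $\sigma$ lies in one of the two components of $U\setminus\Delta_z$. Call this component $V$.

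\textit{Claim 2:} There is $s\in(0,\delta/10)$ with $\cS\cap V\cap B_s(z)=\emptyset$.

Otherwise there are points $q_l\in\cS\cap V$ converging to $z$. The disks $\Delta_{q_l}$ and $\Delta_z$ are disjoint in $B_{\delta/2}(z)$. Indeed, by Theorem \ref{CM}(2) a common point would be a regular point of $\cL$. The two disks would agree near it, hence throughout $B_{\delta/2}(z)$, and $q_l$ would lie on $\Delta_z$.

A subsequence of the minimal graphs $\Delta_{q_l}$ converges smoothly near $\overline U$. The limit passes through $z$ and lies on one side of $\Delta_z$, so it coincides with $\Delta_z$ by the maximum principle. For large $l$, the disk $\Delta_{q_l}$ therefore separates $\sigma(0)$ from $z$ in $U$. Then $\sigma$ meets it, contrary to Claim 1. This proves Claim 2.

Now let $y\in\Sigma\cap V\cap B_{s/2}(z)$. The intrinsic ball in $L$ of radius $d(y,z)/2$ about $y$ cannot meet $\Delta_z$, since otherwise $y$ would lie on $\Delta_z$. So it stays in $V\cap B_{3s/4}(z)$, at a positive distance from $z$. By Claim 2, it stays in a compact subset of $M\setminus\cS$, and hence it has compact closure in $L$. Theorem \ref{lam}(a) gives
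\[
|A|(y)\le C/d(y,z).
\]
It follows that the closure of $(\Sigma\cap V)\cup\Delta_z$ in $B_{s/2}(z)\setminus\{z\}$ is a minimal lamination satisfying the hypothesis of Theorem \ref{lam}(c). It therefore extends across $z$.

In a chart of the extended lamination at $z$, the end of $\sigma$ lies in a single plaque. That plaque contains $z$, so it is part of $\Delta_z$. This contradicts Claim 1. Hence $\Sigma$ is complete.
\end{proof}

\begin{proof}[Proof of Proposition \ref{limit}]
By Lemma \ref{complete} and (H), the set $\cS$ is empty. The conclusion is then part of Theorem \ref{CM}.
\end{proof}

\section{Genus bound and consequences}

The following lemma is the last ingredient in the proof of Theorem \ref{main}.

\begin{lemma}\label{genus}
Assume (H). Every leaf $\Sigma$ of the lamination in Proposition \ref{limit} has genus zero.
\end{lemma}

\begin{proof}
The leaf is properly embedded and $H_1(M;\Z_2)=0$, so it separates $M$ and is two-sided. Let $\Sigma'\subset\Sigma$ be a compact connected domain. By $(*)$, for large $j$ a part of $D_j$ is a finite covering of $\Sigma'$, embedded in a tubular neighborhood $\Sigma'\times(-\epsilon,\epsilon)$. Its top sheet is a graph over $\Sigma'$. Hence $\Sigma'$ is diffeomorphic to a domain in a disk.
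\end{proof}

\begin{proof}[Proof of Theorem \ref{topology}]
Suppose that (i) and (ii) fail. Then $M$ is non-compact by Theorem \ref{minmax}, so (H) holds. By Proposition \ref{clean}, $H_1(M;\Z_2)=0$. By Proposition \ref{disks}, every $M_j$ embeds in a ball. So neither hypothesis of the theorem holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{curvature}]
If the Ricci curvature is positive, there is no complete two-sided stable minimal surface \cite{SY}, so (ii) or (iii) holds. If the scalar curvature has a positive lower bound, every such surface is compact \cite{GL}. In that case the surface in (i) is properly embedded as well.
\end{proof}

Our method leaves one case of the corresponding question about proper surfaces undecided.

\begin{question}
Suppose a complete three-manifold contains a complete embedded minimal surface with stable two-sided cover. Must it contain a properly embedded minimal surface?
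\end{question}

\appendix

\section{Domains of small volume}

\begin{lemma}\label{thin}
Let $N$ be a closed Riemannian three-manifold in which every closed embedded surface is two-sided. There is $\epsilon>0$ with the following property. Let $D\subset N$ be a compact connected domain of volume less than $\epsilon$ whose boundary is non-empty and consists of stable minimal surfaces. Then $\partial D$ has exactly two components, and the area of each is at most twice that of the other.
\end{lemma}

\begin{proof}
By Theorem \ref{lam}(a), the curvature of $\partial D$ is bounded independently of $D$. So near each of its points, $\partial D$ contains a graph of a definite size, which we call a sheet. If two disjoint sheets have centers within distance $2\delta$, then near these centers each is a graph over the other, with gradient tending to zero as $\delta\to0$. Fix $\delta$ so small that this gradient is less than $1/100$.

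For $x\in\partial D$, consider the inward normal segment of length $2\delta$. Suppose it does not meet $\partial D$ again. Then the ball of radius $\delta/2$ about its midpoint lies in $D$, because a sheet entering this ball would be almost parallel to the sheet through $x$ and would cross the segment. This is impossible if $\epsilon$ is less than the volume of every ball of radius $\delta/2$.

So each such segment meets a first further sheet. Near $x$, the domain $D$ is the thin slab between these two sheets. The union of these slabs is open and closed in $D$, so it is all of $D$. The points equidistant from the two sheets form a closed connected embedded surface, and $D$ is an interval bundle over it. This surface is two-sided, so the bundle is trivial. Hence $\partial D$ has two components, each a graph over the other with small height and gradient. The area bound follows.
\end{proof}

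\section{Mean convex caps}

\begin{lemma}\label{cap}
Let $S$ be a closed connected orientable surface. Let $dt^2+g_t$ be a metric on a neighborhood of $S\times\{1\}$ in $S\times\R$ such that the area forms of $g_t$ have positive $t$-derivative. Then there is a Riemannian handlebody with boundary $S\times\{1\}$ which has this metric near its boundary and contains no closed minimal surface.
\end{lemma}

\begin{proof}
Let $H\subset\R^3$ be a strictly mean convex handlebody of the same genus as $S$, for instance a suitable thin neighborhood of a graph \cite{LM}. Identify $\partial H$ with $S$. In normal coordinates near $\partial H=S\times\{0\}$, the Euclidean metric is $dt^2+e_t$, and the area forms of $e_t$ have positive derivative. Scale $H$ down until the area form of $e_0$ is pointwise smaller than that of $g_1$.

Choose a smooth family of metrics $k_t$ on $S$, for $t\in[0,1]$, equal to $e_t$ near $t=0$ and to $g_t$ near $t=1$. Choose also a smooth family of area forms $\mu_t$ with $\partial_t\mu_t>0$, equal to the area forms of $e_t$ near $t=0$ and of $g_t$ near $t=1$. Multiply $k_t$ by a positive function so that its area form becomes $\mu_t$. This does not change $k_t$ near the ends of the interval.

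Attach $(S\times[0,1],\,dt^2+k_t)$ to $H$. Every slice $S\times\{t\}$ is strictly mean convex. If a closed minimal surface met $S\times(0,1]$, it would touch a slice from the inside at a maximum of $t$, which is impossible. So it would lie in $H\subset\R^3$, which is also impossible.
\end{proof}

\end{document}
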